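\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{A circle method and a Hasse principle over function fields of curves over number fields}
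\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Browning asked whether there is a version of the circle method over $\Q(t)$. We give one, for forms whose coefficients vary over an arbitrary projective scheme over $\Q$ and which have large rank at every point. We deduce a Hasse principle for sections of a smooth hypersurface in a projective bundle over a curve over a number field. The number of variables required depends only on the degree of the fibers. The one global obstruction is a parity condition at the real places. It is vacuous over $\Q(t)$, but over $\Q(\sqrt2)(t)$ it occurs in arbitrarily many variables.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve over a number field $k$, and let $f$ be a form of degree $d\ge2$ in $n$ variables over $k(C)$. A basic question is when $f$ has a nontrivial zero. For nonsingular forms over $k$ itself, Birch \cite{Birch} and Skinner \cite{Skinner} use the circle method to prove the Hasse principle for $n>2^d(d-1)$. The method also works over function fields of curves over finite fields (\cite{Lee,BV,HL,HL26}). In Problem 1 of \cite{AIM}, Browning asks whether it can be developed over $\Q(t)$ and whether a Hasse principle holds there, and Wooley points out that the major arcs are hard to understand. In this paper, we develop such a method and prove a Hasse principle relative to the places of $k$.

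Let $E$ be a vector bundle of rank $n$ on $C$, let $M$ be a line bundle, and let $f\in H^0(C,\Sym^dE^\vee\otimes M)$ be nonzero. It cuts out a hypersurface $\X$ in the bundle $\PP(E)$ of lines in $E$, and the projective zeros of $f$ over $k(C)$ are the sections of $\X\to C$. For a section $\sigma$, put $L_\sigma=\sigma^*\cO(1)$. For a real place $v$ and a line bundle $L$ on $C_{k_v}$, let $w_v(L)\in H^1(C(k_v),\Z/2)$ be the first Stiefel--Whitney class of the real locus of $L$.

Our main result is the following.

\begin{thm}\label{thm:main}
For every $d\ge2$ there is an integer $n_0(d)$ with the following property. Suppose $n\ge n_0(d)$ and $\X$ is smooth over $k$. Then $\X\to C$ has a section if and only if there are sections $\sigma_v$ over all completions $k_v$, and a line bundle $L$ on $C$, such that
\[
w_v(L_{\sigma_v})=w_v(L)\quad\text{for every real place }v.
\]
\end{thm}

For $C=\PP^1_\Q$, one of $\cO$ and $\cO(1)$ satisfies the condition on $L$. So we obtain:

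\begin{cor}\label{cor:Qt}
Keep the hypotheses of Theorem \ref{thm:main}, and suppose that $k(C)=\Q(t)$ or that $k$ is totally imaginary. Then $f$ has a nontrivial zero over $k(C)$ if and only if it has one over $k_v(C)$ for every place $v$ of $k$.
\end{cor}

\begin{rem}\label{rem:n0}
By Brauer's reduction to diagonal forms \cite{Brauer} and Birch's bound for those \cite{BirchDiag}, there is an integer $n_{\mathrm{Br}}(d)$ such that, over any finite extension of any $\Q_p$, any $d$ forms of degrees $1,2,\dots,d$ in at least $n_{\mathrm{Br}}(d)$ variables have a common nontrivial zero. We take
\[
n_0(d)=\max\left(\left((2^d+2)d^4\right)^{d-1}+2,\ n_{\mathrm{Br}}(d)+1\right).
\]
For instance, $n_0(2)=98$. The bound does not involve $k$, the genus of $C$, or the degrees of $E$ and $M$.
\end{rem}

\begin{rem}
Only the total space is assumed smooth, so singular fibers are allowed. An example is $\sum A_j(t)x_j^d$, where the $A_j$ are squarefree, pairwise coprime and of equal degree. We do not treat forms with arbitrary degenerations.
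\end{rem}

Theorem \ref{thm:main} comes from an asymptotic formula that holds over a base of any dimension. Let $B\subset\PP^N_\Q$ be a closed subscheme of dimension $r\ge0$, and let $E$, $M$ and $f$ be as above, with $B$ in place of $C$.

\begin{defn}
For $b\in B(\CC)$, the \emph{Birch rank} of the form $f_b$ is the codimension of $\{\nabla f_b=0\}$ in the fiber $E_b$. We write $\rho(f)$ for its minimum over all $b$.
\end{defn}

For an integer $e$, substitution into $f$ is a homogeneous polynomial map of degree $d$,
\[
F\colon H^0(B,E(e))\to H^0(B,M(de)).
\]
Identify the source with $\Q^m$ and the target with $\Q^R$ in such a way that $F$ has integer coefficients. A zero of $F$ is \emph{nonsingular} if the differential of $F$ is surjective there.

\begin{thm}\label{thm:count}
Suppose
\[
\rho(f)\ge r+\left((r+1)(2^{d-1}+1)d^{N+1}\right)^{d-1}.
\]
Then the following hold for every sufficiently large $e$. Let $\mathfrak B\subset[-1,1]^m$ be a box with sides of positive length at most $1$.
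\begin{enumerate}
\item There is $\delta>0$ such that, as $P\to\infty$ and uniformly in $u\in\Z^R$,
\[
\#\{x\in\Z^m\cap P\mathfrak B:F(x)=u\}=\mathfrak S(u)\,\mathfrak J(P^{-d}u)\,P^{m-dR}+O(P^{m-dR-\delta}).
\]
Here $\mathfrak S$ and $\mathfrak J$ are the singular series and singular integral \eqref{eq:SJ}, and both converge absolutely.
\item If $F$ has nonsingular zeros in the interior of $\mathfrak B$ and in every $\Z_p^m$, then $\mathfrak S(0)\mathfrak J(0)>0$.
\item The variety $\{F=0\}$ is geometrically irreducible.
\end{enumerate}
\end{thm}

The exponent $\delta$ and the implied constant may depend on all the data, including $e$. What matters for us is that the rank required depends only on $d$ and $N$.

To see why this is needed, take $B=\PP^1$ and $E$ trivial. The local sections in Theorem \ref{thm:main} can have large degree, so we have no control over $e$. The map $F$ then has more than $de$ components, and the first of them, the value at $t=0$, involves only $n$ variables. The general theorems on systems of forms, due to Birch \cite{Birch} and Rydin Myerson \cite{RM}, require the rank of every form in the pencil to grow with the number of equations. Brandes \cite{Brandes} exploits the shape of $F$ when $f$ has constant coefficients and $e=1$. Over finite fields, Browning and Yamagishi \cite{BY} and Mishra \cite{Mishra} treat constant coefficients on $\PP^2$ and $\PP^r$ for every $e$, with $n$ growing with $e$. For quadratic forms over $k(C)$ there are also cohomological methods (see \cite{LPS}). We know of no earlier result like Theorem \ref{thm:main} for $d\ge3$.

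We now outline the proof of Theorem \ref{thm:count}. As in \cite{HL}, the frequencies $\alpha$ are linear functionals on a space of global sections. The exponential sum has little cancellation not only near rational $\alpha$, but also when $\alpha$ is supported on a small subscheme of $B$, and for mixtures of the two. We never classify such $\alpha$. Instead, we bound the sum by a power greater than one of a function whose integral counts solutions of
\begin{equation}\label{eq:model}
\sum_j a_{1j}a_{2j}\cdots a_{dj}=u
\end{equation}
in integer polynomials $a_{ij}$.

There are three steps. First, the counting function produced by Weyl differencing can only increase, up to a constant, when its variables are restricted. This is the analogue over $\Z$ of the monotonicity of analytic rank \cite{Lovett}. Second, a multilinear form of large rank has a large diagonal restriction. For a single tensor this is a lower bound for the subrank (compare \cite{DMZ,CY}), and we obtain one over all of $B$ at once. Third, the coefficient equations of \eqref{eq:model} can be removed one at a time in lexicographic order, each with the optimal saving. Here we split each exponent into $d$ nearly equal parts, as in \cite{BY,Mishra}. Since different equations use up different coefficients of the $a_{ij}$, a bounded number of summands suffices.

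To deduce Theorem \ref{thm:main}, we must turn arbitrary local sections into nonsingular zeros of one and the same system $F$. We do this by smoothing combs as in \cite{KMM,GHS}, with teeth in Galois orbits as in \cite{KolLocal}.

We close the introduction by showing that both the parity condition and some lower bound on $n$ are needed.

\begin{example}
Let $k=\Q(\sqrt2)$, $C=\PP^1$, $d=2$ and $n\ge9$. Consider
\[
f_1=(t_0^2+t_1^2)\Big(2x_1^2-\sum x_i^2\Big),\qquad
f_2=2(t_0x_1+t_1x_2)^2-(t_0^2+t_1^2)\sum x_i^2 .
\]
Choose $f$ of bidegree $(2,2)$ over $k$, with $\X$ smooth, very close to $f_1$ at one real place and to $f_2$ at the other. All real fibers are indefinite, so there are real sections by Witt's theorem \cite{Witt}. There are sections at the finite places, since quadratic forms in nine variables over $k_v(t)$ are isotropic \cite{Leep}.

Suppose a section over $k$ is given by coprime binary forms $x_i$ of degree $e$. At the first place $x_1$ has no real zero, so $e$ is even. At the second, $t_0x_1+t_1x_2$ has no real zero, so $e$ is odd. Hence there is no section.

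For the bound on $n$, we follow Wooley's remark in \cite{AIM}. Let $q_1=q_2=0$ be a quartic del Pezzo surface over $\Q$ that violates the Hasse principle \cite{BSD}. By the Amer--Brumer theorem \cite{Brumer}, the conclusion of Corollary \ref{cor:Qt} fails for $f=t_0q_1+t_1q_2$, where $n=5$.
\end{example}

\section{Nonsingular solutions over local fields}\label{sec:local}

In this section, $\X\to C$ is as in Theorem \ref{thm:main}, $g$ is the genus of $C$, and $v$ is a place of $k$. For a line bundle $L$ on $C_{k_v}$, let
\[
F_L\colon H^0(E\otimes L)\to H^0(M\otimes L^{\otimes d})
\]
be the map induced by $f$. Starting from one section over $k_v$, we produce nonsingular zeros of $F_L$ for many $L$.

\begin{lem}\label{lem:fibers}
We have $\rho(f)\ge n-1$, and every section avoids the singular points of the fibers.
\end{lem}

\begin{proof}
Trivialize $E$ and $M$ near a geometric point $b$, with local parameter $t$. Since $\X$ is smooth, the form $(\partial f/\partial t)_b$ has no zero on the projective set $\{\nabla f_b=0\}$. That set is therefore finite. The second claim holds because the differential of $\X\to C$ is surjective along a section.
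\end{proof}

\begin{notation}
A section $\sigma$ is given by a nowhere vanishing $x\in H^0(E\otimes L_\sigma)$. By Lemma \ref{lem:fibers}, the map $df_x\colon E\otimes L_\sigma\to M\otimes L_\sigma^{\otimes d}$ is surjective. Let $\cK_\sigma$ be its kernel and $\cN_\sigma$ the normal bundle of $\sigma(C)$ in $\X$. The Euler sequence gives
\begin{equation}\label{eq:euler}
0\to\cO\xrightarrow{\ x\ }\cK_\sigma\to\cN_\sigma\to0 .
\end{equation}
Let $\X^\circ$ be the set of points of smooth fibers that lie on no non-free line of the fiber. It is open because the relative Fano scheme is proper. It is nonempty because in characteristic zero the non-free lines do not cover a variety (see \cite[II.3]{KolBook}).

Call $\sigma$ \emph{good} if $H^1(\cN_\sigma)=0$ and $\sigma(C)$ meets $\X^\circ$.
\end{notation}

\begin{lem}\label{lem:good}
If there is a section $\sigma$ over $k_v$, then there is a good section $\sigma'$ over $k_v$. If $v$ is real, we can arrange that $w_v(L_{\sigma'})=w_v(L_\sigma)$.
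\end{lem}

\begin{proof}
We first work over $\overline{k_v}$. The smooth fibers are Fano of dimension at least $3$. Hence through any point of such a fiber there is an embedded very free rational curve with general tangent direction (\cite[IV.3 and V.2]{KolBook}). Attach such curves to $\sigma(C)$ in $h$ distinct fibers to form a nodal curve $\Gamma$, with normal bundle $\cN_\Gamma$.

We use two facts from Section 2 of \cite{GHS}. The restriction $\cN'$ of $\cN_\Gamma$ to $\sigma(C)$ is obtained from $\cN_\sigma$ by allowing simple poles at the nodes in the directions of the teeth. If $h$ is large and the points and directions are general, then $H^1(\cN'(-b))=0$ for every point $b$. This vanishing is an open condition, and it persists if further teeth are attached. On each tooth $\cN_\Gamma$ is globally generated. It follows that $\cN_\Gamma$ is globally generated and $H^1(\cN_\Gamma)=0$.

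Next we make $\Gamma$ rational over $k_v$. The $h$ teeth are defined over a finite extension $k'$ of $k_v$, which we take to be $\CC$ if $v$ is archimedean. The space of pairs consisting of a point $b$ and an embedded very free curve in $\X_b$ marked at $\sigma(b)$ is smooth over $C$. So we can move the teeth slightly over $k'$ until their base points are pairwise non-conjugate and each generates $k'$ over $k_v$. Now attach all their conjugates as well.

The resulting curve $\Gamma$ is a smooth $k_v$-point of the Hilbert scheme. A general member of the component through it is smooth and connected of degree one over $C$, so it is a section. Its normal bundle is globally generated with $H^1=0$. These sections therefore sweep out a dense subset of $\X$, and a general one is good. By the implicit function theorem, the $k_v$-points in any neighborhood of $[\Gamma]$ are Zariski dense in the component. Take a good one as $\sigma'$.

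If $v$ is real, the teeth have no real points. So $\sigma'$ is uniformly close to $\sigma$ on $C(k_v)$, and the two classes $w_v$ agree.
\end{proof}

The next lemma changes the line bundle by attaching lines.

\begin{lem}\label{lem:lines}
Let $\sigma$ be a good section over $k_v$, and let $D$ be a reduced effective divisor on $C_{k_v}$ of degree at least $2g+1$. Suppose that for each closed point $b\in D$, the point $\sigma(b)$ lies in $\X^\circ$ and on a line of the fiber defined over the residue field of $b$. Put $L=L_\sigma(D)$. Then $F_L$ has a nonsingular zero over $k_v$ whose associated section meets $\X^\circ$.
\end{lem}

\begin{proof}
Let $x$ define $\sigma$, and write $f(x+y)=\sum_{j=1}^df_j(y)$ with $f_j$ homogeneous of degree $j$ in $y$. Let $\zeta\in H^0(\cO(D))$ have divisor $D$. For $y\in H^0(E\otimes L)$ and a scalar $\eta$, we have
\[
F_L(\zeta x+\eta y)=\sum_{j=1}^d\eta^j\zeta^{d-j}f_j(y),\qquad f_j(y)\in V_j:=H^0\big(M\otimes L_\sigma^{\otimes d}(jD)\big).
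\]
Multiplication by $\zeta$ gives inclusions $V_1\subset\dots\subset V_d$. Choose subspaces $W_j$ with $V_j=W_1\oplus\dots\oplus W_j$. The $W_j$-component of the sum above has the form $\eta^j\Phi_j(\eta,y)$ with $\Phi_j$ polynomial. Here $\Phi_1(0,y)=df_x(y)$. For $j\ge2$, the value $\Phi_j(0,y)$ is the class of $f_j(y)$ in $V_j/V_{j-1}$, which we identify with $f_j(y)|_D$.

We have $H^1(\cO(D))=H^1(\cN_\sigma)=0$. By \eqref{eq:euler}, it follows that $H^1(\cK_\sigma(D))=0$, so $\Phi_1(0,\cdot)$ is surjective with kernel $H^0(\cK_\sigma(D))$. It also follows that
\begin{equation}\label{eq:eval}
H^0(\cK_\sigma(D))\to\cN_\sigma(D)|_D
\end{equation}
is surjective. Choose $y_0\in H^0(\cK_\sigma(D))$ such that $x(b)$ and $y_0(b)$ span the given line for each $b\in D$. Then $\Phi(0,y_0)=0$.

We claim that $\Phi(0,\cdot)$ is a submersion at $y_0$. For $b\in D$ and $z\in E_b$, we have an identity of polynomials in $\lambda$,
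\[
\nabla f_b\big(x(b)+\lambda y_0(b)\big)\cdot z=\sum_{j=1}^d\lambda^{j-1}(df_j)_{y_0(b)}(z).
\]
Freeness of the line says that the left side runs over all polynomials of degree at most $d-1$ as $z$ varies. The left side vanishes for $z=x(b)$, because the line lies in the fiber. Hence $df_2,\dots,df_d$ induce independent linear forms on the fiber of $\cN_\sigma$ at $b$. The claim now follows from the surjectivity of $\Phi_1(0,\cdot)$ and of \eqref{eq:eval}.

By the implicit function theorem, for small $\eta\ne0$ there is a $y$ close to $y_0$ at which $\Phi(\eta,\cdot)$ vanishes and is a submersion. Then $\zeta x+\eta y$ is a nonsingular zero of $F_L$. At any fixed point outside $D$, its section tends to $\sigma$ as $\eta\to0$. So it meets $\X^\circ$.
\end{proof}

Regard $C$ as a smooth projective curve over $\Q$, and fix an embedding $C\subset\PP^3_\Q$ with coordinates $t_0,\dots,t_3$. Twists refer to this embedding.

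\begin{prop}\label{prop:local}
Let $L$ be a line bundle on $C$ and $\sigma$ a good section over $k_v$. If $v$ is real, assume $w_v(L_\sigma)=w_v(L)$. Then for all large even $e$, the map $F_{L(e)}$ has a nonsingular zero over $k_v$ whose section meets $\X^\circ$. If $v$ is not real, it suffices that $\deg L(e)\ge\deg L_\sigma+2g+1$.
\end{prop}

\begin{proof}
Put $A=L\otimes L_\sigma^{-1}$. If $\deg A(e)\ge2g+1$, then $A(e)$ is very ample. A general section of it has a reduced divisor $D$ with $\sigma(D)\subset\X^\circ$. The lines of the fiber through $\sigma(b)$ are given by forms of degrees $1,\dots,d$ in $n-1$ variables. These have a nontrivial zero when the residue field of $b$ is $\CC$, and also when it is $p$-adic by Remark \ref{rem:n0}. So Lemma \ref{lem:lines} applies as long as $D$ has no real point.

Suppose $v$ is real, and put $\Delta=\sum t_i^2$. By assumption, $A$ has a continuous nowhere vanishing real section $\tau$ over $C(k_v)$. Choose $c$ such that $A(2c)$ is generated by sections $\zeta_i$, and write $\Delta^c\tau=\sum\varphi_i\zeta_i$ with $\varphi_i$ continuous. By the Stone--Weierstrass theorem, for all large $j$ we can approximate each $\varphi_i$ closely by $p_i/\Delta^j$, with $p_i$ a form of degree $2j$. Then $\sum p_i\zeta_i$ is a section of $A(2c+2j)$ with no real zero. This is an open condition, so we may also take the section to be general.
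\end{proof}

\section{Reduction to the counting theorem}

Proposition \ref{prop:local} handles finitely many places at a time. In this section, we use irreducibility and the Lang--Weil bound to find one value of $e$ that works at all places.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:count}]
If $\sigma$ is a section over $k$, take $\sigma_v=\sigma$ and $L=L_\sigma$. Conversely, suppose $(\sigma_v)$ and $L$ are given. By Lemma \ref{lem:good}, we may assume that every $\sigma_v$ is good.

By Lemma \ref{lem:fibers} and the choice of $n_0(d)$, Theorem \ref{thm:count} applies to $B=C\subset\PP^3_\Q$ and the bundles $E\otimes L$ and $M\otimes L^{\otimes d}$. The map $F$ of that theorem is the Weil restriction of $F_{L(e)}$ from $k$ to $\Q$. By part (iii), the $k$-variety $Z_e=\{F_{L(e)}=0\}$ is geometrically irreducible for large $e$.

Let $Z_e^\circ\subset Z_e$ be the open set of nonsingular zeros whose sections meet $\X^\circ$. For large $e$, the bundle $M\otimes L(e)^{\otimes d}$ is globally generated and $H^1(E\otimes L(e))=0$. The first property implies that a nonsingular zero vanishes nowhere, so that its section $\sigma$ has $L_\sigma\cong L(e)$. The second then gives $H^1(\cK_\sigma)=0$, and so $H^1(\cN_\sigma)=0$. Hence the points of $Z_e^\circ$ give good sections.

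Applying Proposition \ref{prop:local} at a single place, we can fix a large $e_1$ with $Z_{e_1}^\circ\neq\emptyset$. This variety is smooth and geometrically irreducible. By the Lang--Weil bound \cite{LW} and Hensel's lemma, it has a $k_v$-point for every $v$ outside a finite set $\Sigma$ containing the archimedean places. For $v\notin\Sigma$, replace $\sigma_v$ by the section given by such a point.

Proposition \ref{prop:local} now provides a nonsingular zero of $F_{L(e)}$ at every $v\notin\Sigma$ as soon as $e\ge e_1+2g+1$. It does so at every $v\in\Sigma$ once $e$ is large and even. For such $e$, the map $F$ has nonsingular zeros over $\R$ and over every $\Q_p$. By homogeneity, we may take the latter in $\Z_p^m$, and the former in the interior of a box $\mathfrak B$ not containing $0$. Parts (i) and (ii) of Theorem \ref{thm:count} then give a nontrivial zero of $F_{L(e)}$ over $k$, and hence a section.
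\end{proof}

\section{The exponential sum and the major arcs}\label{sec:major}

From now on we are in the situation of Theorem \ref{thm:count}. In this section, we reduce that theorem to a bound on the minor arcs.

\begin{notation}
We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the distance to the nearest integer vector, and $\psi(z)=\exp(2\pi iz)$. The number $\ep>0$ is arbitrary and may change from line to line. Implied constants may depend on $\ep$ and on all the fixed data, but not on $P$, $u$ or $\alpha$.

A vector $\alpha\in\R^R$ is a real linear functional on $H^0(B,M(de))$. Put
\[
S(\alpha)=\sum_{x\in\Z^m\cap P\mathfrak B}\psi(\alpha\cdot F(x)).
\]
The count in Theorem \ref{thm:count} is the integral of $S(\alpha)\psi(-\alpha\cdot u)$ over $(\R/\Z)^R$. Let
\[
S_{q,a}=q^{-m}\sum_{x\bmod q}\psi(a\cdot F(x)/q),\qquad I(\gamma)=\int_{\mathfrak B}\psi(\gamma\cdot F(x))\,dx,
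\]
where $a$ always runs over vectors modulo $q$ with $\gcd(q,a)=1$, and let
\begin{equation}\label{eq:SJ}
\mathfrak S(u)=\sum_{q,a}S_{q,a}\,\psi(-a\cdot u/q),\qquad\mathfrak J(y)=\int_{\R^R}I(\gamma)\psi(-\gamma\cdot y)\,d\gamma .
\end{equation}
For $Y\ge1$, let $\mathfrak M(Y)$ be the set of $\alpha=a/q+P^{-d}\gamma$ with $\max(q,|\gamma|)\le Y$. Put $Q=P^{1/(2R+4)}$. The \emph{major arcs} are $\mathfrak M(Q)$, and the \emph{minor arcs} $\mathfrak m$ are their complement.
\end{notation}

\begin{prop}\label{prop:minor}
For every sufficiently large $e$, there is $\delta_0\in(0,1)$ such that
\[
\int_{\mathfrak m}|S(\alpha)|\,d\alpha\ll P^{m-dR}Q^{-\delta_0}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:count} assuming Proposition \ref{prop:minor}]
For large $P$, the boxes making up $\mathfrak M(2Q)$ are disjoint, and their total measure is $O(Q^{2R+1}P^{-dR})$. On these boxes, splitting into residue classes modulo $q$ and comparing each sum with an integral gives
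\[
S(a/q+P^{-d}\gamma)=P^m\left(S_{q,a}I(\gamma)+O(Q^2/P)\right).
\]
The error term contributes $O(P^{m-dR}Q^{-1})$ to an integral over any part of $\mathfrak M(2Q)$. Since $\mathfrak M(2Q)\setminus\mathfrak M(Q)\subset\mathfrak m$, Proposition \ref{prop:minor} gives
\[
\sum_{q,a}\int_{Q<\max(q,|\gamma|)\le2Q}|S_{q,a}I(\gamma)|\,d\gamma\ll Q^{-\delta_0}.
\]
This inequality does not mention $P$, and it holds for all large $Q$. Summing dyadically, we get
\begin{equation}\label{eq:tail}
\sum_{q,a}\int_{\max(q,|\gamma|)>Q}|S_{q,a}I(\gamma)|\,d\gamma\ll Q^{-\delta_0}.
\end{equation}
The term $q=1$ shows that $I$ is integrable. Restricting to small $\gamma$, where $|I(\gamma)|\gg1$, shows that
\begin{equation}\label{eq:series}
\sum_{q>Q}\sum_a|S_{q,a}|\ll Q^{-\delta_0}.
\end{equation}
By \eqref{eq:tail}, the major arcs contribute $P^{m-dR}(\mathfrak S(u)\mathfrak J(P^{-d}u)+O(Q^{-\delta_0}))$. This proves (i).

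By \eqref{eq:series}, $\mathfrak S(0)$ is the absolutely convergent product of the $p$-adic densities of $\{F=0\}$. By Hensel's lemma, a nonsingular zero in $\Z_p^m$ makes the factor at $p$ positive. Since $I$ is integrable, $\mathfrak J$ is a continuous density for the pushforward under $F$ of Lebesgue measure on $\mathfrak B$. A nonsingular zero in the interior of $\mathfrak B$ therefore gives $\mathfrak J(0)>0$. This proves (ii).

Finally, \eqref{eq:series} gives
\[
\#\{x\in\mathbb F_p^m:F(x)=0\}=p^{m-R}\Big(1+\sum_aS_{p,a}\Big)=p^{m-R}\big(1+O(p^{-\delta_0})\big).
\]
Every geometric component of $\{F=0\}$ has dimension at least $m-R$. Apply the Lang--Weil bound at large primes that split completely in a field of definition of the components. It shows that there is only one component, which proves (iii).
\end{proof}

\section{Weyl differencing and restriction}

In this section, we bound $S(\alpha)$ by a counting function attached to a multilinear form, and record the two properties of that function that we need.

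\begin{notation}
Let $\theta$ be a real multilinear form on $\Z^{m_1}\times\dots\times\Z^{m_d}$. We view $\theta(x_1,\dots,x_{d-1},\cdot)$ as a vector in $\R^{m_d}$, and put
\[
\nu(\theta)=\frac{\#\{(x_1,\dots,x_{d-1}):|x_i|\le P,\ \|\theta(x_1,\dots,x_{d-1},\cdot)\|\le1/P\}}{P^{m_1+\dots+m_{d-1}}}.
\]
If $\theta\oplus\theta'$ denotes the sum of two forms in disjoint sets of variables, then $\nu(\theta\oplus\theta')=\nu(\theta)\nu(\theta')$.

Let $T\colon E^{\otimes d}\to M$ be the symmetric multilinear map with $T(x,\dots,x)=d!\,f(x)$. We use the same letter for the maps it induces on sections. In particular, we have $T\colon(\Z^m)^d\to\Z^R$.
\end{notation}

Weyl differencing, in the form of Lemmas 2.1 and 2.2 of \cite{Birch}, gives
\begin{equation}\label{eq:weyl}
\left|P^{-m}S(\alpha)\right|^{2^{d-1}}\ll P^\ep\,\nu(\alpha\cdot T).
\end{equation}

\begin{lem}\label{lem:restrict}
Let $\iota_i\colon\Z^{m_i'}\to\Z^{m_i}$ be linear maps, and put $\theta'(a_1,\dots,a_d)=\theta(\iota_1a_1,\dots,\iota_da_d)$. Then $\nu(\theta)\ll\nu(\theta')$, with a constant depending only on the $\iota_i$.
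\end{lem}

\begin{proof}
Fix $i<d$, a constant $c\ge1$, and a homomorphism $\varphi\colon\Z^{m_i}\to(\R/\Z)^{m_d'}$. Let $\Omega$ be the set of $x$ with $|x|\le P$ and $\|\varphi(x)\|\le c/P$. We claim that, uniformly in $\varphi$,
\begin{equation}\label{eq:slot}
P^{-m_i}\#\Omega\ll P^{-m_i'}\#\{a:|a|\le P,\ \|\varphi(\iota_ia)\|\le1/P\}.
\end{equation}
Divide the ball $\|\cdot\|\le c/P$ into $O(1)$ cells of diameter at most $1/P$. Sort the pairs $(x,a)$, with $x\in\Omega$ and $a$ an integer point of $[0,P]^{m_i'}$, by the value of $x-\iota_ia$ and by the cell containing $\varphi(x)$. There are $O(P^{m_i})$ classes, so some class contains $\gg P^{m_i'-m_i}\#\Omega$ pairs. Fix $(x_0,a_0)$ in that class. As $(x,a)$ runs over the class, the vectors $a-a_0$ are distinct and satisfy $\iota_i(a-a_0)=x-x_0$. So they are all counted on the right of \eqref{eq:slot}, which proves the claim.

Every tuple counted by $\nu(\theta)$ satisfies $\|\theta(x_1,\dots,x_{d-1},\iota_d\,\cdot)\|\le c/P$ for a suitable $c$. Now apply \eqref{eq:slot} for $i=1,\dots,d-1$ in turn, each time with the other variables fixed.
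\end{proof}

\begin{lem}\label{lem:mean}
Let $\Theta\colon\Z^{m_1}\times\dots\times\Z^{m_d}\to\Z^R$ be multilinear. Then
\[
\int_{(\R/\Z)^R}\nu(\alpha\cdot\Theta)\,d\alpha\ll P^{-(m_1+\dots+m_d)}\,\#\{|x_i|\le P:\Theta(x_1,\dots,x_d)=0\}.
\]
\end{lem}

\begin{proof}
If $\|\beta\|\le1/P$, then the numbers $\psi(\beta y)$ with $y\in\Z\cap[0,P/4]$ lie in a quarter of the unit circle. Hence every $x=(x_1,\dots,x_{d-1})$ counted by $\nu(\alpha\cdot\Theta)$ satisfies
\[
1\ll P^{-2m_d}\Big|\sum_{y\in\Z^{m_d}\cap[0,P/4]^{m_d}}\psi(\alpha\cdot\Theta(x,y))\Big|^2 .
\]
The integral of the right side over $\alpha$ is $\ll P^{-m_d}\#\{|y|\le P:\Theta(x,y)=0\}$. Summing over all $x$ with $|x_i|\le P$ finishes the proof.
\end{proof}

\section{Diagonalizing over the base}

In this section, we find sections of a fixed twist of $E$ on which $T$ is diagonal. This is the only place where the hypothesis on $\rho(f)$ enters. Put
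\[
s=(r+1)(2^{d-1}+1)d^{N+1},
\]
so that $\rho:=\rho(f)\ge r+s^{d-1}$. We will use the following fact twice: if $Y$ is a closed cone in a vector space and $W$ is a linear subspace, then the codimension of $Y$ is at least the codimension of $Y\cap W$ in $W$.

\begin{lem}\label{lem:indep}
Suppose $E(c_1)$ is globally generated. Then there are sections $v_{ij}\in H^0(B,E(c_1))$, for $1\le i\le d-1$ and $1\le j\le s$, such that at every $b\in B(\CC)$ the $s^{d-1}$ linear forms
\[
T(v_{1j_1},\dots,v_{d-1,j_{d-1}},\cdot),\qquad1\le j_1,\dots,j_{d-1}\le s,
\]
on $E_b$ are linearly independent.
\end{lem}

\begin{proof}
Fix $b$. The cone $Y_b=\{T(x_1,\dots,x_{d-1},\cdot)=0\}\subset E_b^{d-1}$ meets the diagonal in $\{\nabla f_b=0\}$. So it has codimension at least $\rho$, as in \cite{Birch}.

Next, fix a nonzero vector $(\lambda_J)$ indexed by $J=(j_1,\dots,j_{d-1})$. Consider the cone of $(x_{ij})\in E_b^{(d-1)s}$ such that
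\[
\sum_J\lambda_J\,T(x_{1j_1},\dots,x_{d-1,j_{d-1}},\cdot)=0 .
\]
Choose $J$ with $\lambda_J\ne0$. The cone meets the subspace where $x_{ij}=0$ for all $j\ne j_i$ in a copy of $Y_b$. So it also has codimension at least $\rho$.

Evaluation at $b$ is surjective. Hence the tuples of sections $(v_{ij})$ satisfying this relation at $b$ have codimension at least $\rho$. The pair $(b,[\lambda])$ varies in a space of dimension $r+s^{d-1}-1<\rho$. So a general tuple satisfies no relation at any point, and we may choose it rational.
\end{proof}

\begin{prop}\label{prop:diag}
There are an integer $c$, sections $\omega_0,\dots,\omega_r$ generating $M(dc)$, and sections $v_{ij}\in H^0(B,E(c))$ for $1\le i\le d$ and $1\le j\le s$, such that
\[
T(v_{1j_1},\dots,v_{dj_d})=\begin{cases}\omega_{j\bmod(r+1)}&\text{if }j_1=\dots=j_d=j,\\0&\text{otherwise.}\end{cases}
\]
\end{prop}

\begin{proof}
The linear forms of Lemma \ref{lem:indep} define a map $E\to M((d-1)c_1)^{\oplus s^{d-1}}$, which is surjective by Nakayama's lemma. Choose $c\ge c_1$ so large that its twist by $c$ is surjective on global sections and $M((d-1)c_1+c)$ is globally generated.

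Take general sections $\omega_0',\dots,\omega_r'$ of this line bundle and general linear forms $\ell_0,\dots,\ell_r$. Since $\dim B=r$, the products $\ell_l\omega_l'$ have no common zero on $B$. By the choice of $c$, there are $v_{dj}\in H^0(B,E(c))$ for which the required identities hold with $\omega'$ in place of $\omega$. To make the degrees equal, multiply each $v_{ij}$ with $i<d$ by $\ell_{j\bmod(r+1)}^{\,c-c_1}$, and put $\omega_l=\ell_l^{(d-1)(c-c_1)}\omega_l'$.
\end{proof}

\section{Bounding sums of products}

In this section, we count solutions of \eqref{eq:model}. Neither $B$ nor $f$ plays a role.

\begin{notation}
Let $A_h$ be the lattice of forms of degree $h$ in $\Z[t_0,\dots,t_N]$, with its basis of monomials, and let $H_h$ be its rank. For an exponent vector $\mu\in\Z_{\ge0}^{N+1}$, we write $\deg\mu$ for the sum of its entries.
\end{notation}

The following lemma lets us discard variables once their values have been fixed.

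\begin{lem}\label{lem:affine}
Let $\Theta$ be a multilinear map on $\Z^{m_1}\times\dots\times\Z^{m_d}$, and let $\Lambda_i\subset\Z^{m_i}$ be subgroups. For any $z_i\in\Z^{m_i}$ and any $u$,
\begin{multline*}
\#\{y_i\in\Lambda_i,\ |y_i|\le P:\Theta(z_1+y_1,\dots,z_d+y_d)=u\}\\
\le\#\{y_i\in\Lambda_i,\ |y_i|\le2P:\Theta(y_1,\dots,y_d)=0\}.
\end{multline*}
\end{lem}

\begin{proof}
Fix $y_2,\dots,y_d$. Subtracting one solution $y_1$ from all the others gives distinct solutions of $\Theta(y_1,z_2+y_2,\dots,z_d+y_d)=0$ with $|y_1|\le2P$. Repeat this in each of the remaining variables.
\end{proof}

\begin{prop}\label{prop:products}
Let $h\ge0$. Uniformly in $u\in A_{dh}$, the number of solutions of
\[
\sum_{j=1}^{d^{N+1}}a_{1j}a_{2j}\cdots a_{dj}=u,\qquad a_{ij}\in A_h,\quad|a_{ij}|\le P,
\]
is $O\big(P^{d^{N+2}H_h-dH_{dh}+\ep}\big)$.
\end{prop}

\begin{proof}
There are $d^N$ vectors $\kappa\in\{0,\dots,d-1\}^{N+1}$ with $d\mid\deg\kappa$. Re-index the summands by pairs $(\kappa,j)$ with $1\le j\le d$. For each $\kappa$, fix a decomposition $\kappa=\kappa_1+\dots+\kappa_d$ into exponent vectors of equal degree.

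Every exponent $\mu$ of degree $dh$ can be written uniquely as $\kappa+d\beta$, with $\beta$ an exponent vector. Then $\deg(\kappa_i+\beta)=h$ for each $i$. Attach to $\mu$ the block of $d^2$ variables
\[
X_\mu=\big(\text{coefficient of }t^{\kappa_i+\beta}\text{ in }a_{i,(\kappa,j)}\big)_{1\le i,j\le d}.
\]
Different $\mu$ give disjoint blocks.

Order the exponents of degree $dh$ lexicographically as $\mu_1<\dots<\mu_H$, where $H=H_{dh}$. Let $J_l(P)$ be the number of solutions with $u=0$ in which all variables outside $X_{\mu_1},\dots,X_{\mu_l}$ vanish. Thus $J_0(P)=1$. We claim that
\begin{equation}\label{eq:peel}
J_l(P)\ll P^{d^2-d+\ep}J_{l-1}(2P).
\end{equation}

Consider a solution counted by $J_l(P)$, and expand the summand $(\kappa,j)$. Each nonzero term is a multiple of a product of monomials $t^{\kappa_i+\beta_i}$ with $\kappa+d\beta_i\le\mu_l$ for all $i$. Its exponent is
\[
\kappa+\beta_1+\dots+\beta_d=\frac1d\sum_{i=1}^d(\kappa+d\beta_i).
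\]
The lexicographic order is compatible with addition, so this equals $\mu_l$ only if $\kappa+d\beta_i=\mu_l$ for every $i$. Writing $X_{\mu_l}=(z_{ij})$, we find that the coefficient of $t^{\mu_l}$ gives the equation
\[
\sum_{j=1}^dz_{1j}z_{2j}\cdots z_{dj}=0 .
\]
This equation has $O(P^{d^2-d})$ solutions in which all $d$ products vanish. In any other solution, some product is nonzero and is determined by the remaining $d^2-d$ variables. By the divisor bound, there are $O(P^{d^2-d+\ep})$ choices of $X_{\mu_l}$ in total. For each choice, Lemma \ref{lem:affine} bounds the number of possibilities for the earlier blocks by $J_{l-1}(2P)$. This proves \eqref{eq:peel}.

Iterating gives $J_H(P)\ll P^{(d^2-d)H+\ep}$. Finally, there are $d^{N+2}H_h-d^2H$ variables that lie in no block. Once they are fixed, Lemma \ref{lem:affine} leaves at most $J_H(2P)$ solutions of the original equation. The result follows.
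\end{proof}

\section{Completing the count}

It remains to prove Proposition \ref{prop:minor}. Take $c$, $\omega_l$ and $v_{ij}$ from Proposition \ref{prop:diag}. They do not depend on $e$. Put $h=e-c$.

The $\omega_l$ define a surjection $\cO_{\PP^N}^{\,r+1}\to M(dc)$ of coherent sheaves on $\PP^N_\Q$. By Serre vanishing, for all large $e$ the map
\[
\Pi\colon A_{dh}^{\,r+1}\otimes\Q\to H^0(B,M(de)),\qquad(u_0,\dots,u_r)\mapsto\sum_lu_l\omega_l,
\]
is surjective. Fix such an $e$ with $h\ge0$. After multiplying all the $v_{ij}$ by one positive integer, and the $\omega_l$ by its $d$th power, we may assume that $A_hv_{ij}\subset\Z^m$ and $A_{dh}\omega_l\subset\Z^R$.

\begin{notation}
Let $\Theta$ be the $\Z^R$-valued multilinear map
\[
\Theta(a)=\sum_{l=0}^r\omega_l\sum_{j=1}^{d^{N+1}}a_{1lj}\,a_{2lj}\cdots a_{dlj},\qquad a_{ilj}\in A_h,
\]
and put $G(\alpha)=\nu(\alpha\cdot\Theta)$.
\end{notation}

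Restrict $T$ along the maps $A_h^s\to\Z^m$ given by $(a_j)\mapsto\sum_ja_jv_{ij}$. By Proposition \ref{prop:diag} and the choice of $s$, the result is the sum of $2^{d-1}+1$ copies of $\Theta$ in disjoint variables. So \eqref{eq:weyl} and Lemma \ref{lem:restrict} give
\begin{equation}\label{eq:key}
|S(\alpha)|\ll P^{m+\ep}\,G(\alpha)^{1+2^{1-d}}.
\end{equation}
We integrate one factor of $G$ and bound the rest pointwise.

\begin{lem}\label{lem:Gmean}
We have $\int_{(\R/\Z)^R}G(\alpha)\,d\alpha\ll P^{-dR+\ep}$.
\end{lem}

\begin{proof}
Suppose $\Theta(a)=0$ and $|a|\le P$. Then the $r+1$ inner sums form an integer point of $\ker\Pi$ of size $O(P^d)$. Since $\Pi$ is surjective, there are $O(P^{d((r+1)H_{dh}-R)})$ such points. By Proposition \ref{prop:products}, each arises from $O(P^{(r+1)(d^{N+2}H_h-dH_{dh})+\ep})$ tuples $a$. The map $\Theta$ has $(r+1)d^{N+2}H_h$ variables, so the claim follows from Lemma \ref{lem:mean}.
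\end{proof}

\begin{lem}\label{lem:Gsup}
For $\alpha\in\mathfrak m$, we have $G(\alpha)\ll P^\ep Q^{-1/(2R)}$.
\end{lem}

\begin{proof}
Put $Y=Q^{1/(2R)}$. Since $\Pi$ is surjective, we can choose linearly independent vectors $y_1,\dots,y_R\in\Z^R$ of the form $t^\mu\omega_l$ with $\deg\mu=dh$. Put $\theta_i=\alpha\cdot y_i$. By Dirichlet's theorem, there are coprime $a_i,q_i$ with
\[
1\le q_i\le P^d/Y,\qquad|q_i\theta_i-a_i|\le YP^{-d}.
\]
Suppose $q_i\le Y$ for all $i$. Then $q=|\det(y_1,\dots,y_R)|\,q_1\cdots q_R$ satisfies $q\ll Q^{1/2}$ and $\|q\alpha\|\ll Q^{1/2}P^{-d}$. For large $P$, this puts $\alpha$ in $\mathfrak M(Q)$. Hence $q_i>Y$ for some $i$.

Write $y_i=t^\mu\omega_l$, and factor $t^\mu$ into $d$ monomials of degree $h$. In one summand of $\Theta$ belonging to $\omega_l$, restrict the $d$ variables to the integer multiples of these monomials. Set all other variables to zero. This turns $\alpha\cdot\Theta$ into the form $\theta_iz_1\cdots z_d$ on $\Z\times\dots\times\Z$. By Lemma \ref{lem:restrict} and the divisor bound,
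\[
G(\alpha)\ll P^{-1}+P^{1-d+\ep}\,\#\{1\le z\le P^{d-1}:\|\theta_iz\|\le1/P\}.
\]
Since $|\theta_i-a_i/q_i|\le q_i^{-2}$, any $q_i$ consecutive integers include $O(1+q_i/P)$ such $z$. Therefore
\[
G(\alpha)\ll P^\ep\left(\frac1P+\frac1{q_i}+\frac{q_i}{P^d}\right)\ll\frac{P^\ep}{Y}.\qedhere
\]
\end{proof}

Combining \eqref{eq:key} with Lemmas \ref{lem:Gmean} and \ref{lem:Gsup}, we obtain
\[
\int_{\mathfrak m}|S(\alpha)|\,d\alpha\ll P^{m+\ep}\Big(\sup_{\mathfrak m}G\Big)^{2^{1-d}}\int G(\alpha)\,d\alpha\ll P^{m-dR+\ep}\,Q^{-2^{-d}/R}.
\]
Since $Q$ is a fixed power of $P$, Proposition \ref{prop:minor} holds with $\delta_0=2^{-d-1}/R$. Theorems \ref{thm:count} and \ref{thm:main} follow.

\end{document}
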